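\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mca}[1]{\mathcal{#1}}
\newcommand{\bs}{\backslash}

\title{Large scale geometry and smooth rigidity of actions of $AN$ and of parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=KAN$ be a connected semisimple Lie group with trivial center and with no factor which is compact or isomorphic to $\PSL(2,\bb{R})$, and let $\Gamma$ be a cocompact lattice in $G$. We prove two rigidity theorems for the action of a closed subgroup $H\supset AN$ on $\Gamma\bs G$ by right multiplication. Neither makes an assumption on the real rank.

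The first is global. If $H$ is connected, then every $C^\infty$ locally free action of $H$ which is topologically orbit equivalent to the homogeneous action is $C^\infty$ conjugate to it, up to an automorphism of $H$.

The second is local. If $H$ is $AN$ or a parabolic subgroup, then the same conclusion holds for every $C^\infty$ action which is $C^1$ close to the homogeneous one. In real rank one, Asaoka had proved local rigidity for the parabolic subgroup of $\SO_0(n,1)$. We obtain the complex, quaternionic and octonionic cases, and also the case of $AN$, whose orbit foliation need not be locally rigid. The proofs start from Maruhashi's idea of reading the orbits of $AN$ as quasiisometries of $G/K$.
\end{abstract}

\tableofcontents

\section*{}
Section \ref{intro} states the results and Section \ref{prelim} gathers the theorems we quote. Sections \ref{reduction} to \ref{regularity} establish a criterion for an action of $AN$ to be homogeneous. The global theorem is derived from this criterion in Section \ref{globalsec}, and the local theorem in Section \ref{localsec}.

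\section{Rigidity of the actions of $AN$ and of parabolic subgroups on $\Gamma\bs G$}\label{intro}
Let $\Gamma$ be a cocompact lattice in a Lie group $G$ and let $H$ be a closed subgroup of $G$. We write $\rho_0$ for the action $\Gamma\bs G\curvearrowleft H$ by right multiplication. Let $M\stackrel{\rho}{\curvearrowleft}H$ be another $C^\infty$ action on a closed manifold. We use the following terms.
\begin{itemize}
\item The action $\rho$ is {\em conjugate to $\rho_0$} if there are a $C^\infty$ diffeomorphism $\pi\colon M\to\Gamma\bs G$ and an automorphism $\phi$ of $H$ such that $\pi(\rho(x,h))=\pi(x)\phi(h)$ for all $x\in M$ and $h\in H$.
\item The action $\rho$ is {\em topologically orbit equivalent to $\rho_0$} if some homeomorphism $F\colon M\to\Gamma\bs G$ carries each orbit of $\rho$ onto an orbit of $\rho_0$. Nothing is required of the parametrizations of the orbits.
\item The action $\rho_0$ is {\em locally rigid} if all $C^\infty$ actions near $\rho_0$ are conjugate to it. We measure nearness in the $C^1$ compact-open topology on maps $\Gamma\bs G\times H\to\Gamma\bs G$.
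\end{itemize}

The model case is the affine subgroup of $\PSL(2,\bb{R})$. Ghys \cite{G1} showed that its volume preserving locally free actions on closed $3$-manifolds are homogeneous. For larger groups we start from the following two theorems.

\begin{thm}[Maruhashi \cite{Ma}]\label{maru}
Suppose that $G=KAN$ is connected and semisimple with finite center, that its real rank is at least $2$, and that none of its simple factors is compact or locally isomorphic to $\SO_0(n,1)$ or $\SU(n,1)$. Suppose that $\Gamma$ is irreducible and $H=AN$. Then every $C^\infty$ locally free action with the same orbits as $\rho_0$ is conjugate to $\rho_0$, by a diffeomorphism preserving each orbit.
\end{thm}

\begin{thm}[Asaoka \cite{A2}]\label{asa}
Let $G=\SO_0(n,1)$ with $n\geq3$ and let $H$ be a proper parabolic subgroup. Then every action sufficiently $C^\infty$ close to $\rho_0$ is conjugate to $\rho_0$.
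\end{thm}

In Theorem \ref{maru} the orbit foliation is fixed, together with its smooth structure. In Theorem \ref{asa} it is allowed to move, and this leaves the local rigidity problem for the other groups of real rank one. We solve that problem, and we also prove a statement which needs no closeness at all.

From now on, {\em $G$ is a connected semisimple Lie group with trivial center, none of whose simple factors is compact or isomorphic to $\PSL(2,\bb{R})$}. The cocompact lattice $\Gamma$ is arbitrary. We fix an Iwasawa decomposition $G=KAN$ and put $S=AN$.

\begin{thm}\label{global}
Let $H$ be a closed connected subgroup of $G$ containing $S$. Let $\rho$ be a $C^\infty$ locally free action of $H$ on a closed manifold which is topologically orbit equivalent to $\rho_0$ by a homeomorphism $F$. Then $\rho$ is conjugate to $\rho_0$. The conjugacy can be chosen to send every orbit to the same orbit as $F$ does.
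\end{thm}

\begin{thm}\label{local}
Let $H$ be $S$ or a parabolic subgroup of $G$. Then $\rho_0$ is locally rigid. The conjugacy and the automorphism can be chosen $C^0$ close to the identity.
\end{thm}

Theorem \ref{global} says in particular that $F$ is $C^\infty$ transversally to the orbits and that $M$ is diffeomorphic to $\Gamma\bs G$. Its extreme case $H=G$ is a form of Mostow rigidity. When $H=S$ and $F$ is the identity, its conclusion is that of Theorem \ref{maru}.

The main novelty is in real rank one. Theorem \ref{local} covers the parabolic subgroups of the adjoint groups of $\SU(n,1)$, $\Sp(n,1)$ and $F_4^{-20}$, and it covers $AN$ in these groups and in $\SO_0(n,1)$. Theorem \ref{global} is a higher dimensional relative of the smooth rigidity theorem of Ghys \cite{G2} for Fuchsian groups.

In higher rank much is known by other methods. Kanai \cite{Ka} and Katok--Spatzier \cite{KS} proved local rigidity of boundary actions, and Wang \cite{W} proved it for many homogeneous actions. Brown, Rodriguez Hertz and Wang \cite{BRW} showed that smooth actions which are topological factors of higher rank boundary actions are standard. In their setting, with $H$ parabolic, this gives another route to the transverse smoothness of $F$. Their proof uses measure rigidity of higher rank abelian actions, which is not available in rank one.

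Both of our theorems come from one criterion. We say that an action $M\curvearrowleft S$ is {\em coupled with $\Gamma$} if $M$ has a connected normal covering $\hat{M}$ with deck group $\Gamma$ on which the lifted action of $S$ is proper and has compact quotient. Such an action is locally free, since $S$ has no nontrivial compact subgroup. Let $\nu$ be the normal bundle of its orbit foliation, with any continuous norm. Let $\Sigma_+$ be the set of roots of $\mf{a}$ in $\mf{n}$, and let $A_+$ be the open Weyl chamber. For $a\in A_+$ and a compact invariant set $Z\subset M$, put
\begin{equation*}
\kappa(a)=\min_{\lambda\in\Sigma_+}\lambda(\log a),\qquad
\tau_Z(a)=\lim_{k\to\infty}\frac1k\log\max_{x\in Z}\left\lVert D_x\rho(\cdot,a^{-k})|_\nu\right\rVert.
\end{equation*}
Thus $\kappa(a)$ is the slowest rate at which $a^{-1}$ expands the $N$-orbits, and $\tau_Z(a)$ is the fastest rate at which it expands transversally to the $S$-orbits.

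\begin{thm}\label{criterion}
Let $\rho$ be a $C^\infty$ action of $S$ on a closed connected manifold $M$ with $\dim M\leq\dim G$. Assume that $\rho$ is coupled with $\Gamma$ and that $\tau_M(a)<\kappa(a)$ for some $a\in A_+$. Then there are a $C^\infty$ covering map $\pi\colon M\to\Gamma\bs G$ and $\Phi\in\Aut(S)$ such that $\pi(\rho(x,s))=\pi(x)\Phi(s)$ for all $x\in M$ and $s\in S$.
\end{thm}

No hyperbolicity transverse to the orbits is assumed. The proof has three steps.
\begin{enumerate}
\item From large scale geometry to a continuous factor (Proposition \ref{factor}).\\
Each orbit in $\hat{M}$ defines a quasiisometry from $S\simeq G/K$ to $G/K$, and the theorems of Kleiner--Leeb and Pansu apply to it. This is the key idea of \cite{Ma}, where it identifies the coefficients of a leafwise cohomology. Here it produces an equivariant map from a minimal set to $\Gamma\bs G$. In rank one we add the zooming argument of Mostow and Tukia \cite{Mo,T}. The large scale geometry of leaves is also used by Pansu--Zimmer \cite{PZ}, and by Connell, Islam, Nguyen and Spatzier \cite{CINS}, who construct continuous semiconjugacies of boundary actions.
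\item From a continuous factor to a differentiable one (Proposition \ref{regular}).\\
Each point of the Furstenberg boundary gives an $N$-valued function, which solves a cohomological equation twisted by the positive roots. We solve the equation by a series, as in the invariant section theorem \cite{HPS}. Finitely many of these functions are coordinates on $G$. This last point is similar in spirit to the matching functions of Gogolev and Rodriguez Hertz \cite{GR}.
\item From a differentiable factor to a $C^\infty$ covering (Corollary \ref{cover}).\\
A dimension count shows that the minimal set is all of $M$. Then Step 2 can be repeated with every order of differentiability.
\end{enumerate}

Theorems \ref{global} and \ref{local} both fail for $G=\PSL(2,\bb{R})$. Asaoka \cite{A1} constructed orbit-preserving deformations of $\rho_0$ which preserve no volume when $H^1(\Gamma;\bb{R})\neq0$. We do not treat irreducible lattices in products having this factor. We also do not know whether the assumption $\tau_M(a)<\kappa(a)$ can be removed from Theorem \ref{criterion}.

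\begin{rem}
For $H=S$, Theorem \ref{local} cannot be split into local rigidity of the orbit foliation followed by a statement like Theorem \ref{maru}, because the foliation may be flexible. Let $G=\PSL(2,\bb{C})$ and suppose $H^1(\Gamma;\bb{R})\neq0$. Take a nontrivial one-parameter group of characters $\chi_t$ of $\Gamma$ with values in the circle $Z_K(A)$. Following Ghys \cite{G3}, let $\Gamma$ act on $G$ by $g\mapsto\gamma g\chi_t(\gamma)^{-1}$. This action permutes the cosets $gS$, so it deforms the orbit foliation. A loxodromic element $\gamma$ has an attracting circle in $G/S$, and its rotation number there is shifted by $\chi_t(\gamma)$. Up to sign these numbers form a countable topological invariant of the foliation. Hence uncountably many topologically distinct foliations occur for small $t$.
\end{rem}

\section{Preliminaries}\label{prelim}
This section fixes notation and states the results used later.

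\subsection{Semisimple groups}
Let $L=Z_K(A)$, let $N^-$ be opposite to $N$, and put $P=LAN$ and $P^-=N^-LA$. We give $\mf{g}$ the inner product defined by the Killing form and the Cartan involution. The restricted root spaces are then orthogonal.

Let $X=G/K$, with base point $o$. We identify $S$ with $X$ by $s\mapsto so$, which gives $S$ a left invariant Riemannian metric. Automorphisms of $S$ are biLipschitz. Let $\Aut(S,A)$ be the group of automorphisms of $S$ preserving $A$. Its elements preserve $N=[S,S]$ and permute $\Sigma_+$, so they preserve $A_+$ and $\kappa$.

We use the following standard facts; see \cite{Hel,Kn,Mo}.
\begin{enumerate}
\item[(F1)] An element of $G$ with bounded displacement on $X$ is the identity. The center of $\Gamma$ is trivial.
\item[(F2)] Multiplication $P^-\times N\to G$ is a diffeomorphism onto an open dense set. The closure of every $N$-orbit in $G/P$ contains the point $P$.
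\item[(F3)] The normalizer of $S$ is $P$. There are finitely many subgroups containing $P$, and each is the normalizer of its Lie algebra.
\item[(F4)] Every isometry of $X$ has the form $go\mapsto g_1\psi(g)o$, where $g_1\in G$ and $\psi\in\Aut(G)$ preserves $K$, $A$ and $N$. Such automorphisms $\psi$ form a compact group.
\end{enumerate}

\subsection{Quasiisometries of symmetric spaces}
Let $G_1,\ldots,G_l$ be the simple factors of $G$, so that $X=X_1\times\cdots\times X_l$. The next statement is Theorems 1.1.2 and 1.1.3 of \cite{KL}, together with Mostow's quasiisometric classification in rank one.

\begin{thm}[Kleiner--Leeb \cite{KL}]\label{KL}
Let $q$ be a quasiisometry of $X$.
\begin{enumerate}
\item There are a permutation $\sigma$ with $G_i\simeq G_{\sigma(i)}$ and quasiisometries $q_i\colon X_i\to X_{\sigma(i)}$ such that $q$ is at bounded distance from the product of the $q_i$.
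\item If $G$ is simple of real rank at least $2$, then $q$ is at bounded distance from an isometry.
\end{enumerate}
All constants depend only on $X$ and the quasiisometry constants of $q$.
\end{thm}

Suppose that $G$ is simple of real rank $1$. Then $\dim N\geq2$, since $G\neq\PSL(2,\bb{R})$. We have $\partial X=N\cup\{\infty\}$, where $S$ fixes $\infty$, the group $N$ acts on itself by left translations, and $a\in A$ acts by the dilation $\delta_a(n)=ana^{-1}$. We give $N$ its Carnot--Carath\'eodory distance.

\begin{thm}[Mostow \cite{Mo}, Pansu \cite{Pa}]\label{pansu}
A quasiisometry $q$ of $X$ extends to a homeomorphism $\partial q$ of $\partial X$. If $\partial q$ fixes $\infty$, then $b=\partial q|_N$ is quasisymmetric, with data depending only on the constants of $q$. For $a\in A_+$ and almost every $n_0\in N$, the maps
\begin{equation*}
n\mapsto\delta_a^j\left(b(n_0)^{-1}b\left(n_0\delta_a^{-j}(n)\right)\right)
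\end{equation*}
converge locally uniformly, as $j\to\infty$, to an automorphism of $N$ commuting with the dilations.
\end{thm}

\subsection{Facts from dynamics}
\begin{thm}[Veech \cite{V}]\label{veech}
The action $\Gamma\bs G\curvearrowleft N$ is minimal, and hence so is $\Gamma\bs G\curvearrowleft S$.
\end{thm}

For reducible $\Gamma$ this follows from the irreducible case, because a subgroup of finite index in $\Gamma$ is a product of irreducible lattices.

\begin{thm}[Schreiber \cite{Sch}; Pesin, see Ruelle \cite{Ru}]\label{pesin}
Let $T$ be a $C^\infty$ diffeomorphism of a closed manifold.
\begin{enumerate}
\item Let $(\varphi_k)$ be a subadditive sequence of continuous functions on a compact invariant set. Then $\lim\frac1k\max\varphi_k$ is the supremum of $\lim\frac1k\int\varphi_k\,d\mu$ over the ergodic measures $\mu$ on that set.
\item Let $\mu$ be an ergodic measure. Through $\mu$-almost every $x$ there is an embedded $C^1$ disc $W$ such that $T_xW$ is the sum of the Oseledets spaces with negative exponents, and the intrinsic diameter of $T^k(W)$ tends to $0$ as $k\to\infty$.
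\end{enumerate}
\end{thm}

\section{Reduction of Theorem \ref{criterion} to Propositions \ref{factor} and \ref{regular}}\label{reduction}
Let $M\stackrel{\rho}{\curvearrowleft}S$ be a $C^\infty$ action on a closed manifold which is coupled with $\Gamma$. On $\hat{M}$ we let $\Gamma$ act on the left, and we write $xs$ for the lifted action of $S$. The two actions commute. The preimage of $Z\subset M$ in $\hat{M}$ is denoted by $\hat{Z}$.

Since $X$ is contractible, there is a continuous $\Gamma$-equivariant map $f\colon\hat{M}\to X$. For $x\in\hat{M}$ define
\begin{equation*}
q_x\colon S\to X,\qquad q_x(s)=f(xs).
\end{equation*}

\begin{lem}\label{qi}
Each $q_x$ is a quasiisometry.
\end{lem}

\begin{proof}
The map $f$ is proper, because $\Gamma$ acts cocompactly on $\hat{M}$ and properly on $X$. The function $d(f(z),f(zt))$ of $(z,t)\in\hat{M}\times S$ is $\Gamma$-invariant, so to estimate it we may keep $z$ in a compact set. It is bounded when $t$ is bounded. It tends to infinity with $t$, uniformly in $z$, since $f$ and the action of $S$ are proper. Taking $z=xs$ shows that $q_x$ is coarsely Lipschitz and uniformly proper.

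Choose a compact set $E$ with $ES=\hat{M}$. For every $\gamma\in\Gamma$ the orbit $\gamma^{-1}xS$ meets $E$, so the image of $q_x$ meets $\gamma f(E)$. Hence this image is coarsely dense. A coarse equivalence between geodesic spaces is a quasiisometry.
\end{proof}

The two propositions below are proved in Sections \ref{factorsec} and \ref{regularity}.

\begin{prop}\label{factor}
There are a minimal set $Z\subset M$, an automorphism $\Phi\in\Aut(S,A)$, a continuous map $\pi\colon\hat{Z}\to G$ and a constant $C$ such that
\begin{gather}
\pi(\gamma xs)=\gamma\pi(x)\Phi(s),\label{equiv}\\
d\left(\pi(x)\Phi(s)o,f(xs)\right)\leq C\label{close}
\end{gather}
for all $\gamma\in\Gamma$, $x\in\hat{Z}$ and $s\in S$. The constant $C$, and a compact subset of $\Aut(S,A)$ containing $\Phi$, can be chosen to depend only on $G$ and the quasiisometry constants of one of the maps $q_x$.
\end{prop}

A map on a relatively open subset of $\hat{Z}$ is said to be {\em of class $C^r$} if, near each point, it is the restriction of a $C^r$ map defined on an open subset of $\hat{M}$.

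\begin{prop}\label{regular}
Let $Z\subset M$ be a compact invariant set, let $\Phi\in\Aut(S,A)$, and let $\pi\colon\hat{Z}\to G$ be a continuous map satisfying \eqref{equiv}. If $r\geq1$ is an integer and $r\tau_Z(a)<\kappa(a)$ for some $a\in A_+$, then $\pi$ is of class $C^r$.
\end{prop}

\begin{cor}\label{cover}
Let $Z$, $\Phi$ and $\pi$ be as in Proposition \ref{regular}, with $Z$ minimal. Assume that $\dim M\leq\dim G$ and that $\tau_Z(a)<\kappa(a)$ for some $a\in A_+$. Then $Z=M$, and $\pi$ descends to a $C^\infty$ covering map $M\to\Gamma\bs G$.
\end{cor}

\begin{proof}
By Proposition \ref{regular}, $\pi$ is of class $C^1$. By Theorem \ref{veech}, it maps $\hat{Z}$ onto $G$. Write $\hat{Z}$ as a countable union of compact sets $Z_i$, each contained in an open set $U_i$ on which there is a $C^1$ map $\pi_i$ agreeing with $\pi$ on $\hat{Z}\cap U_i$.

Let $C_i\subset Z_i$ be the compact set where $D\pi_i$ has rank less than $\dim G$. As $\dim M\leq\dim G$, Sard's theorem applies to $C^1$ maps. So the compact set $\pi(C_i)$ has measure zero and is nowhere dense. The set $Z_i\setminus C_i$ is a countable union of compact sets, each contained in an open set which $\pi_i$ maps diffeomorphically onto an open subset of $G$. By Baire's theorem one of these compact sets has an image with nonempty interior. That set then has nonempty interior in $\hat{M}$.

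Hence $\hat{Z}$ has an interior point at which $D\pi$ is invertible. The set of such points is open and invariant under $\Gamma$ and $S$, so by minimality it is all of $\hat{Z}$. Thus $Z$ is open and closed in the connected manifold $M$. Therefore $Z=M$, and $\pi$ descends to a $C^1$ covering map.

The derivative of this map identifies $\nu$ with the normal bundle of $\rho_0$, whose fiber is $\mf{g}/\mf{s}\simeq\mf{l}\oplus\mf{n}^-$. It turns the action of $a^{-k}$ into $\Ad(\Phi(a))^k$, which is bounded on $\mf{g}/\mf{s}$ for $k\geq0$. So $\tau_M(a)\leq0$, and Proposition \ref{regular} applies with every $r$.
\end{proof}

Since $\tau_Z(a)\leq\tau_M(a)$, Theorem \ref{criterion} follows from Proposition \ref{factor} and Corollary \ref{cover}.

\section{Proof of Proposition \ref{factor}}\label{factorsec}
In $\SO_0(n,1)$ and $\SU(n,1)$, a quasiisometry need not be close to any algebraic map. It is enough for us that this holds for a limit of its translates.

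\begin{lem}\label{zoom}
Let $q\colon S\to X$ be a quasiisometry. There are $\Phi\in\Aut(S,A)$, sequences $s_j\in S$ and $g_j\in G$, and a constant $C$ such that
\begin{equation*}
\limsup_{j\to\infty}d\left(g_jq(s_js),\Phi(s)o\right)\leq C\quad\text{for all }s\in S.
\end{equation*}
The constant $C$, and a compact subset of $\Aut(S,A)$ containing $\Phi$, can be chosen to depend only on $G$ and the constants of $q$.
\end{lem}

We first deduce Proposition \ref{factor}. Apply the lemma to $q_x$ for some $x\in\hat{M}$. After passing to a subsequence, there are $\gamma_j\in\Gamma$ such that $\gamma_jxs_j$ converges to a point $y\in\hat{M}$. We have
\begin{equation*}
g_jq_x(s_js)=g_j\gamma_j^{-1}f(\gamma_jxs_js).
\end{equation*}
The case $s=1$ shows that $g_j\gamma_j^{-1}$ is bounded, so we may assume that it converges to some $g^{-1}$. Then
\begin{equation}\label{shadow}
d\left(g\Phi(s)o,f(ys)\right)\leq C\quad\text{for all }s\in S.
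\end{equation}

Consider the set of all pairs $(y,g)\in\hat{M}\times G$ satisfying \eqref{shadow}. It is nonempty and closed, and $g$ is bounded when $y$ is bounded. It is invariant under $(y,g)\mapsto(\gamma ys,\gamma g\Phi(s))$. By (F1), $g$ is determined by $y$. So this set is the graph of a continuous map $\pi$, defined on a closed invariant subset of $\hat{M}$ and satisfying \eqref{equiv} and \eqref{close}. We take for $Z$ a minimal set in the image of that subset in $M$.

It remains to prove Lemma \ref{zoom}.

\subsection{The case where $G$ is simple of real rank at least $2$}
By Theorem \ref{KL} and (F4), $q$ is at uniformly bounded distance from a map $s\mapsto g\psi(s)o$, where $g\in G$ and $\psi$ preserves $K$, $A$ and $N$. Take $s_j=1$, $g_j=g^{-1}$ and $\Phi=\psi|_S$.

\subsection{The case where $G$ is simple of real rank $1$}
After composing $q$ with an element of $G$, we may assume that $\partial q$ fixes $\infty$. Let $b$, $a$ and $n_0$ be as in Theorem \ref{pansu}, and let $D_0$ be the limiting automorphism. It is quasisymmetric with the same data as $b$. So the ratio of the maximum to the minimum of $d(1,D_0(n))$ on the unit sphere of $N$ is uniformly bounded. Therefore, for a suitable $a'\in A$, the automorphism $D=\delta_{a'}D_0$ lies in a compact set depending only on the constants of $q$. Put
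\begin{equation*}
\Phi(na'')=D(n)a''\quad(n\in N,\ a''\in A),\qquad s_j=n_0a^{-j},\qquad g_j=a'a^jb(n_0)^{-1}.
\end{equation*}
Since $D$ commutes with the dilations, $\Phi\in\Aut(S,A)$. The boundary map of $\Phi$ fixes $\infty$ and equals $D$ on $N$. The quasiisometries $q_j(s)=g_jq(s_js)$ have the same constants as $q$, and $\partial q_j\to\partial\Phi$ pointwise.

Fix an ideal triangle $\Delta$ in $X$, and $R_0$ such that $o$ is within $R_0$ of its three sides. Let $s\in S$. Then $so$ is within $R_0$ of the sides of $s\Delta$. Let $\Delta_j$ and $\Delta_\infty$ be the ideal triangles whose vertices are the images of those of $s\Delta$ under $\partial q_j$ and $\partial\Phi$. By the Morse lemma there is a uniform $R_1$ such that $q_j(s)$ is within $R_1$ of the sides of $\Delta_j$, and $\Phi(s)o$ is within $R_1$ of the sides of $\Delta_\infty$.

The vertices of $\Delta_j$ converge to those of $\Delta_\infty$. So for large $j$ the point $\Phi(s)o$ is within $R_1+1$ of the sides of $\Delta_j$. The points within $R_1+1$ of all three sides of an ideal triangle form a set whose diameter is bounded in terms of $R_1$. This gives $C$.

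\subsection{The general case}
Let $\sigma$ be the permutation in Theorem \ref{KL}. Choose $\psi\in\Aut(G)$ which maps $G_i$ to $G_{\sigma(i)}$ and preserves $K$, $A$ and $N$. The map $q\circ\psi^{-1}\colon S\to X$ is uniformly close to a product of quasiisometries $X_i\to X_i$. Applying the two previous cases in each factor, we obtain $\Phi'$, $s_j'$ and $g_j$ for $q\circ\psi^{-1}$. Then $\Phi=\Phi'\circ\psi$, $s_j=\psi^{-1}(s_j')$ and $g_j$ work for $q$. This proves Lemma \ref{zoom}.

\section{Proof of Proposition \ref{regular}}\label{regularity}
Replace $\rho(x,s)$ by $\rho(x,\Phi^{-1}(s))$ and $a$ by $\Phi(a)$. This changes neither $\tau_Z(a)$ nor $\kappa=\kappa(a)$, so we may assume that $\Phi$ is the identity. Fix $\tau>\max\{\tau_Z(a),0\}$ with $r\tau<\kappa$. Note that $\pi\colon\hat{Z}\to G$ is proper, since $\Gamma$ acts cocompactly on $\hat{Z}$ and properly on $G$.

The quotient $Y=\hat{M}/S$ is a closed manifold, and we give it a Riemannian metric. The projection $p\colon\hat{M}\to Y$ is a principal $S$-bundle. It has a $C^\infty$ section $\iota$, because $S$ is contractible. The group $\Gamma$ acts on $Y$, and the formula
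\begin{equation*}
\gamma\iota(y)=\iota(\gamma y)c(\gamma,y)
\end{equation*}
defines a cocycle $c\colon\Gamma\times Y\to S$ which is $C^\infty$ in $y$. For $s\in S$ write $s=\alpha(s)\eta(s)$ with $\alpha(s)\in A$ and $\eta(s)\in N$. We abbreviate $\alpha(c(\gamma,y))$ and $\eta(c(\gamma,y))$ to $\alpha(\gamma,y)$ and $\eta(\gamma,y)$.

\begin{lem}\label{coordinate}
Let $g_0\in G$ and define $\psi\colon g_0P^-N\to N$ by $\psi(g_0bn)=n$ for $b\in P^-$ and $n\in N$. Then $\psi\circ\pi$ is of class $C^r$ on $\pi^{-1}(g_0P^-N)$.
\end{lem}

\begin{proof}
The set $g_0P^-N$ is right $S$-invariant, and $\psi(ga'n')=a'^{-1}\psi(g)a'n'$ for $a'\in A$ and $n'\in N$. So it suffices to study $\psi_0=\psi\circ\pi\circ\iota$. Let $E\subset p(\hat{Z})$ be a compact set on which $\psi_0$ is defined. We show that $\psi_0|_E$ extends to a $C^r$ map $Y\to N$.

\medskip\noindent
{\em Step 1: estimates along one sequence in $\Gamma$.}
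Choose $\gamma_k\in\Gamma$ for $k\geq0$, with $\gamma_0=1$, such that $h_k=\gamma_kg_0a^{-k}$ is bounded. For $y\in E$ put
\begin{equation*}
x_0=\iota(y)\psi_0(y)^{-1},\qquad x_k=\gamma_kx_0a^{-k},\qquad y_k=\gamma_ky.
\end{equation*}
Then $\pi(x_0)=g_0b$, with $b$ in a compact subset of $P^-$. Hence $\pi(x_k)=h_k(a^kba^{-k})$ is bounded, uniformly in $k\geq0$ and $y\in E$. As $\pi$ is proper, all the points $x_k$ lie in one compact subset of $\hat{Z}$. So $x_k=\iota(y_k)s_k$, with $s_k$ in a fixed compact subset of $S$.

Let $\ell\geq1$ and $\beta=\gamma_{k+\ell}\gamma_k^{-1}$. From $x_{k+\ell}=\beta x_ka^{-\ell}$ we get
\begin{equation}\label{cocycle}
c(\beta,y_k)=s_{k+\ell}\,a^\ell s_k^{-1}.
\end{equation}
Since $s_0=\psi_0(y)^{-1}$, a special case is $c(\gamma_k,y)=s_ka^k\psi_0(y)$. Therefore
\begin{equation}\label{limit}
\eta(\gamma_k,y)=\left(a^{-k}\eta(s_k)a^k\right)\psi_0(y)\longrightarrow\psi_0(y)\qquad(k\to\infty).
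\end{equation}

There is a constant $C\geq1$, independent of $k$, $\ell$ and $y\in E$, such that
\begin{equation}\label{rates}
\left\lVert\Ad(\alpha(\beta,y_k))^{-1}|_{\mf{n}}\right\rVert\leq Ce^{-\kappa\ell},\qquad
\left\lVert D_{y_k}\beta\right\rVert\leq Ce^{\tau\ell}.
\end{equation}
The first inequality follows from \eqref{cocycle}. For the second, note that the map $x\mapsto\beta xa^{-\ell}$ covers $\beta\colon Y\to Y$ and sends $x_k$ to $x_{k+\ell}$. For the norm lifted from $M$, its derivative on $\nu$ at $x_k$ is bounded by a constant multiple of $e^{\tau\ell}$. The isomorphisms $Dp\colon\nu_{x_k}\to T_{y_k}Y$ and their inverses are uniformly bounded, because the $x_k$ stay in a compact set.

Fix $\ell$ so large that $u=Ce^{\tau\ell}$ and $v=Ce^{-\kappa\ell}$ satisfy $u^rv<1$. Put $\beta_j=\gamma_{(j+1)\ell}\gamma_{j\ell}^{-1}$. Since $\beta_j=h_{(j+1)\ell}a^\ell h_{j\ell}^{-1}$ is bounded, these elements form a finite subset $B$ of $\Gamma$.

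\medskip\noindent
{\em Step 2: contracting operators.}
Choose $u'>u$ and $v'>v$ with $u'^rv'<1$. For $\beta\in B$ choose a $C^\infty$ function $\chi_\beta\colon Y\to[0,1]$ which equals $1$ on the closed set
\begin{equation*}
\left\{z\in Y\ \middle|\ \lVert D_z\beta\rVert\leq u,\ \lVert\Ad(\alpha(\beta,z))^{-1}|_{\mf{n}}\rVert\leq v\right\}
\end{equation*}
and is supported in the open set where these two norms are less than $u'$ and $v'$. Define an operator on $C^r(Y,\mf{n})$ by
\begin{equation*}
(\mca{L}_\beta\xi)(z)=\chi_\beta(z)\Ad(\alpha(\beta,z))^{-1}\xi(\beta z).
\end{equation*}
By the chain and Leibniz rules there is a constant $C'$ such that, for $0\leq i\leq r$ and $\beta\in B$,
\begin{equation*}
\lVert\nabla^i\mca{L}_\beta\xi\rVert_\infty\leq v'u'^i\lVert\nabla^i\xi\rVert_\infty+C'\sum_{m<i}\lVert\nabla^m\xi\rVert_\infty.
\end{equation*}
Use the norm $\sum_{i\leq r}\epsilon^i\lVert\nabla^i\xi\rVert_\infty$ with $0<\epsilon\leq1$. Then every $\mca{L}_\beta$ has norm at most $v'u'^r+C'r\epsilon$, which is less than $1$ for small $\epsilon$. So the $C^r$ norms of the maps
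\begin{equation*}
\xi_j=\mca{L}_{\beta_0}\cdots\mca{L}_{\beta_{j-1}}\left(\log\eta(\beta_j,\cdot)\right)\colon Y\to\mf{n}
\end{equation*}
decay exponentially in $j$. Regard $N$ as a closed group of unipotent matrices in $\End(\mf{g})$. As $C^r(Y,\End(\mf{g}))$ is a Banach algebra, the products $e^{\xi_k}\cdots e^{\xi_0}$ converge in it to a $C^r$ map $\Psi\colon Y\to N$.

\medskip\noindent
{\em Step 3: identification of the limit.}
Let $y\in E$ and put $\alpha_j=\alpha(\beta_j,y_{j\ell})$ and $\eta_j=\eta(\beta_j,y_{j\ell})$. By \eqref{rates} we have $\chi_{\beta_j}(y_{j\ell})=1$ for all $j$. Hence
\begin{equation*}
e^{\xi_j(y)}=(\alpha_{j-1}\cdots\alpha_0)^{-1}\eta_j(\alpha_{j-1}\cdots\alpha_0).
\end{equation*}
The cocycle identity gives
\begin{equation*}
c(\gamma_{(k+1)\ell},y)=\alpha_k\eta_k\cdots\alpha_0\eta_0=(\alpha_k\cdots\alpha_0)\,e^{\xi_k(y)}\cdots e^{\xi_0(y)}.
\end{equation*}
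By \eqref{limit} we conclude that $\Psi(y)=\psi_0(y)$.
\end{proof}

We now finish the proof of Proposition \ref{regular}. If $\pi(x)=g_0bn$, then $\pi(x)^{-1}g_0P^-=n^{-1}P^-$. So Lemma \ref{coordinate} says that the map
\begin{equation*}
x\mapsto\pi(x)^{-1}g_0P^-\in G/P^-
\end{equation*}
is of class $C^r$ on $\pi^{-1}(g_0P^-N)$.

Fix $x\in\hat{Z}$ and put $g=\pi(x)$. Since $NP^-$ is dense in $G$, we have
\begin{equation*}
\bigcap_{n\in N}\Ad(n)\mf{p}^-=\bigcap_{g'\in G}\Ad(g')\mf{p}^-.
\end{equation*}
This is an ideal of $\mf{g}$ contained in $\mf{p}^-$, and it is zero because $G$ has no compact factor. Choose $n_1,\ldots,n_m\in N$ with $\bigcap_i\Ad(n_i)\mf{p}^-=0$. Then
\begin{equation*}
J\colon G\to(G/P^-)^m,\qquad J(g')=\left(g'^{-1}gn_iP^-\right)_{i=1}^m
\end{equation*}
is an immersion at $g$, so it has a $C^\infty$ left inverse $R$ near $g$. We have $g\in gn_iP^-N$ for every $i$. Thus $J\circ\pi$ is of class $C^r$ near $x$, and so is $\pi=R\circ J\circ\pi$. \qed

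\section{Global rigidity---proof of Theorem \ref{global}}\label{globalsec}
For a closed subgroup $H\supset S$ put $K_H=K\cap H$. Then $H=SK_H=K_HS$. The following lemma passes from $S$ to $H$. It is used again in Section \ref{localsec}.

\begin{lem}\label{extend}
Suppose that a closed subgroup $H\supset S$ acts continuously on $\hat{M}$, commuting with $\Gamma$. Let $\Phi\in\Aut(S)$ and let $\pi\colon\hat{M}\to G$ be a continuous map satisfying \eqref{equiv}. Then $\Phi$ extends to an injective continuous homomorphism $\phi\colon H\to G$ such that $\pi(xh)=\pi(x)\phi(h)$ for all $x\in\hat{M}$ and $h\in H$.
\end{lem}

\begin{proof}
The cocycle $\phi(x,h)=\pi(x)^{-1}\pi(xh)$ is continuous and $\Gamma$-invariant, so it is bounded on $\hat{M}\times K_H$. Given $h\in H$ and $s\in S$, write $hs=s'k$ with $s'\in S$ and $k\in K_H$. Then $\phi(x,h)\Phi(s)=\Phi(s')\phi(xs',k)$. Hence
\begin{equation*}
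d\left(\phi(x,h)\Phi(s)o,\Phi(s')o\right)\leq C
\end{equation*}
for a constant $C$. The element $s'$ does not depend on $x$, and $\Phi(s)o$ runs through $X$. By (F1), $\phi(x,h)$ does not depend on $x$. So it is a homomorphism $\phi(h)$.

Suppose $\phi(h)=1$. As $\Phi$ is biLipschitz, $d(so,s'o)=d(so,hso)$ is bounded in $s$. So $h=1$ by (F1).
\end{proof}

Let $H$, $\rho$ and $F$ be as in Theorem \ref{global}. Pull back the covering $G\to\Gamma\bs G$ by $F$. We get a connected $\Gamma$-covering $\hat{M}\to M$ and a $\Gamma$-equivariant homeomorphism $\hat{F}\colon\hat{M}\to G$. In particular $\dim M=\dim G$.

The universal cover of $H$ acts on $\hat{M}$ and commutes with $\Gamma$. The subgroup $\pi_1(H)$ acts by deck transformations, which must be central in $\Gamma$ and hence trivial. So $H$ itself acts on $\hat{M}$. Define
\begin{equation*}
\theta\colon\hat{M}\to G/H,\qquad\theta(x)=\hat{F}(x)H.
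\end{equation*}

\begin{lem}\label{proper}
The fibers of $\theta$ are the $H$-orbits, and $H$ acts properly on $\hat{M}$. The restriction of $\rho$ to $S$ is coupled with $\Gamma$.
\end{lem}

\begin{proof}
The homeomorphism $\hat{F}$ maps $\Gamma xH$ onto $\Gamma\hat{F}(x)H$. Both sets are countable unions of leaves of a foliation. A path in such a union stays in one leaf, because the union meets each foliation chart in countably many plaques. So $\hat{F}$ maps $xH$ onto $\hat{F}(x)H$, which proves the first assertion. By invariance of domain this is a homeomorphism for the leaf topologies. Therefore
\begin{equation*}
b_x\colon H\to H,\qquad b_x(h)=\hat{F}(x)^{-1}\hat{F}(xh)
\end{equation*}
is a covering map.

Its degree is finite, because an injective endomorphism of the finitely generated abelian group $\pi_1(H)$ has finite cokernel. The degree does not depend on $x$, since the maps $b_x$ are homotopic. The map $(x,h)\mapsto(x,b_x(h))$ of $\hat{M}\times H$ is continuous and locally injective, so it is a local homeomorphism. All its fibers have the same finite cardinality, so it is proper.

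If $x$ and $xh$ stay in a compact set, then $b_x(h)$ is bounded, and hence so is $h$. Thus $H$ acts properly, and so does $S$. Finally $\hat{M}=\hat{F}^{-1}(K)K_HS$, so the quotient by $S$ is compact.
\end{proof}

Let $Z$, $\Phi$ and $\pi$ be given by Proposition \ref{factor}. The map $x\mapsto\pi(x)^{-1}\theta(x)$ descends to a continuous map $Z\to G/H$, and its image is a minimal set for the left action of $S$. The preimage of this set in $G/S$ is compact and $S$-invariant. By (F2) it contains a point $mS$ with $m\in L$. Since $mH$ is fixed by $S$, the minimal set is $\{mH\}$.

Replace $\pi$ by $\pi(\cdot)m$ and $\Phi$ by $m^{-1}\Phi(\cdot)m$. Then $\Phi\in\Aut(S,A)$ and \eqref{equiv} still hold, and
\begin{equation}\label{theta}
\theta(x)=\pi(x)H\quad\text{for all }x\in\hat{Z}.
\end{equation}

\begin{lem}\label{nocontraction}
We have $\tau_Z(a)\leq0$ for every $a\in A_+$.
\end{lem}

\begin{proof}
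Suppose that $\tau_Z(a)>0$, and let $T=\rho(\cdot,a)$. Apply Theorem \ref{pesin} (1) to $T^{-1}$. We find an ergodic measure on $Z$ for which $T$ has a negative Lyapunov exponent on $\nu$. On the tangent bundle of the $S$-orbits, $DT$ acts as $\Ad(a^{-1})$, which contributes $\dim N$ further negative exponents. So the stable disc $W$ of Theorem \ref{pesin} (2) has dimension greater than $\dim N$. Lift it to a disc in $\hat{M}$ through a point $x\in\hat{Z}$. For $x'\in W$ we have $d(xa^k,x'a^k)\to0$ in the metric lifted from $M$.

The map $\omega(z,z')=\pi(z)^{-1}\theta(z')$ from $\hat{Z}\times\hat{M}$ to $G/H$ is continuous and $\Gamma$-invariant. By \eqref{theta} it equals the base point $H$ on the diagonal. As $Z$ is compact, it follows that
\begin{equation*}
\Phi(a)^{-k}\omega(x,x')=\omega(xa^k,x'a^k)\longrightarrow H.
\end{equation*}
Let $\mf{v}$ be the orthogonal complement of $\mf{h}$ in $\mf{g}$. It is $\Ad(A)$-invariant and contained in $\mf{l}\oplus\mf{n}^-$. The map $w\mapsto e^wH$ from $\mf{v}$ to $G/H$ is $A$-equivariant and is a chart near $0$. The operator $\Ad(\Phi(a))^{-1}$ does not decrease the norm of any vector in $\mf{v}$. So the convergence above forces $\omega(x,x')=H$, that is, $\theta(x')=\theta(x)$.

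By Lemma \ref{proper}, $W$ lies in the embedded submanifold $xH$. Along the $H$-orbits $DT$ acts as $\Ad(a^{-1})$ on $\mf{h}$, and the exponentially contracted vectors are exactly those of $\mf{n}$. Hence $\dim W\leq\dim N$, which is a contradiction.
\end{proof}

By Corollary \ref{cover}, $Z=M$ and $\pi\colon\hat{M}\to G$ is a surjective local $C^\infty$ diffeomorphism. Let $\phi$ be given by Lemma \ref{extend}. Since $\theta$ is $H$-invariant, \eqref{theta} gives $\phi(H)\subset H$. An injective continuous endomorphism of a connected Lie group is an automorphism, so $\phi\in\Aut(H)$.

If $\pi(x)=\pi(x')$, then \eqref{theta} and Lemma \ref{proper} give $x'=xh$ for some $h\in H$. Then $\phi(h)=1$, so $x'=x$. Thus $\pi$ is a diffeomorphism, and it descends to a conjugacy $M\to\Gamma\bs G$. By \eqref{theta} it sends each orbit to the same orbit as $F$ does. This proves Theorem \ref{global}.

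\section{Local rigidity---proof of Theorem \ref{local}}\label{localsec}
We may assume that $H=S$ or $H\supset P$. Let $\rho_j$ be $C^\infty$ actions of $H$ on $M=\Gamma\bs G$ converging to $\rho_0$ in the $C^1$ compact-open topology. It suffices to show that, along a subsequence, $\rho_j$ is conjugate to $\rho_0$ by diffeomorphisms and automorphisms converging to the identity.

Take $\hat{M}=G$ and $f(x)=xo$. The action of $S$ lifts to $G$. For large $j$ and $k\in K_H$, the map $\rho_j(\cdot,k)$ is uniformly close to right multiplication by $k$. So it has a lift commuting with $\Gamma$, which depends continuously on $k$. Lifts commuting with $\Gamma$ are unique by (F1). Hence $\rho_j$ lifts to an action $\hat{\rho}_j$ of $H$ on $G$ commuting with $\Gamma$, and $\hat{\rho}_j(x,h)\to xh$ uniformly on compact sets.

\begin{lem}\label{open}
Fix $a\in A_+$. For large $j$, the maps $s\mapsto f(\hat{\rho}_j(x,s))$ are $2$-biLipschitz diffeomorphisms $S\to X$, the restriction of $\rho_j$ to $S$ is coupled with $\Gamma$, and it satisfies $\tau_M(a)\leq\kappa(a)/2$.
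\end{lem}

\begin{proof}
For $\rho_0$ these maps are isometries. The vector fields generating the action of $S$ under $\rho_j$ converge uniformly to those of $\rho_0$. So for large $j$ the derivative of each map, at each point, is a $2$-biLipschitz isomorphism. As $S$ is complete, the map is a covering. As $X$ is simply connected, it is a $2$-biLipschitz diffeomorphism. It follows that $S$ acts properly on $G$, and that every orbit meets the compact set $f^{-1}(o)=K$.

For $\rho_0$ the element $a^{-1}$ acts on $\nu$ as $\Ad(a)$ on $\mf{l}\oplus\mf{n}^-$, with norm at most $1$. The tangent bundles of the $S$-orbits converge uniformly, and so do the derivatives of $\rho_j(\cdot,a^{-1})$. So for large $j$ the corresponding norm for $\rho_j$ is at most $e^{\kappa(a)/2}$ at every point. This gives the bound on $\tau_M(a)$.
\end{proof}

Proposition \ref{factor} and Corollary \ref{cover} now give $\Phi_j\in\Aut(S,A)$ and $\Gamma$-equivariant maps $\pi_j\colon G\to G$ which descend to $C^\infty$ coverings of $M$. They satisfy
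\begin{equation}\label{seq}
\pi_j(\hat{\rho}_j(x,s))=\pi_j(x)\Phi_j(s),\qquad
d\left(\pi_j(x)\Phi_j(s)o,\hat{\rho}_j(x,s)o\right)\leq C.
\end{equation}
By Lemma \ref{open}, $C$ is independent of $j$ and the $\Phi_j$ lie in a compact set. Passing to a subsequence, we may assume that $\Phi_j\to\Phi_\infty$ and $\pi_j(1)\to g_1$.

Let $x_j\to x$ in $G$. The sequence $\pi_j(x_j)$ is bounded by \eqref{seq}, and any limit point $g$ satisfies
\begin{equation*}
d\left(g\Phi_\infty(s)o,xso\right)\leq C\quad\text{for all }s\in S.
\end{equation*}
The same inequality holds with $(g_1,1)$ in place of $(g,x)$. So the isometries $g$ and $xg_1$ are at bounded distance from each other, and $g=xg_1$ by (F1). Thus $\pi_j(x)\to xg_1$ uniformly on compact sets. The first equation in \eqref{seq} then gives $\Phi_\infty(s)=g_1^{-1}sg_1$.

Replace $\pi_j$ by $\pi_j(\cdot)g_1^{-1}$ and $\Phi_j$ by $\Phi_\infty^{-1}\circ\Phi_j$. Now the coverings of $M$ induced by $\pi_j$ converge uniformly to the identity. For large $j$ they are homotopic to the identity, so they are diffeomorphisms. This proves the theorem for $H=S$.

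Finally let $H\supset P$. Lemma \ref{extend} gives injective homomorphisms $\phi_j\colon H\to G$ extending $\Phi_j$, with $\pi_j(\hat{\rho}_j(x,h))=\pi_j(x)\phi_j(h)$. They converge to the inclusion uniformly on compact sets. It remains to show that $\phi_j(H)=H$.

The group $\phi_j(P)$ normalizes $\phi_j(S)=S$, so it lies in $P$ by (F3). The induced endomorphism of the compact Lie group $P/S$ is injective and hence surjective. Therefore $\phi_j(H)\supset\phi_j(P)=P$. By (F3) we may pass to a subsequence along which $\phi_j(H)$ is a fixed parabolic subgroup $H'$. Letting $j\to\infty$ gives $H\subset H'$. The two groups have the same dimension, so they have the same Lie algebra, and $H=H'$ by (F3). This proves Theorem \ref{local}.

\end{document}
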